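\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\vol}{vol}
\newcommand{\weak}{\rightharpoonup}
\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Dirac-Type Operators and Lower Ricci Curvature Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spin Dirac operator under a collapse with bounded diameter and with Ricci curvature bounded below. We show that a subsequence converges in the norm resolvent sense to a first-order self-adjoint operator on a Clifford bundle of constant rank over the limit space. The same holds for any geometric Dirac-type operator whose Weitzenb\"ock term is bounded below. In the noncollapsed case we identify the limit with a Dirac-type operator that is defined intrinsically on the limit space. For a smooth noncollapsed limit we remove the Weitzenb\"ock assumption, and obtain in particular the convergence of the $p$-form spectrum. As an application, we show that under the Ricci and diameter bounds, large scalar curvature on a fixed fraction of the volume forces a large spectral gap for the Dirac operator.
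\end{abstract}
\maketitle

\section{Introduction} \label{sect1}

Lott \cite{Lott} described the limit of the spectrum of a geometric Dirac-type operator when manifolds collapse with bounded diameter and a two-sided bound on sectional curvature. For the Laplacian on functions the corresponding theorem is due to Fukaya \cite{Fukaya}, and Cheeger and Colding \cite{CC3} proved Fukaya's conjecture that a lower Ricci bound is enough. In this paper we take the same step for Dirac operators.

We use the setting of \cite{Lott}. Let $n\ge 2$ and let $G$ be $\SO(n)$ or $\Spin(n)$. Let $V$ be a $G$-Clifford module, that is, a finite-dimensional unitary representation of $G$ with an equivariant linear map $c:\R^n\to\End(V)$ such that
\begin{equation} \label{cliff}
c(\xi)^*=-c(\xi),\qquad c(\xi)^2=-|\xi|^2 .
\end{equation}
(Our $c$ is $-\sqrt{-1}\,\gamma$ in the notation of \cite{Lott}.) Let $M$ be a connected closed Riemannian $n$-manifold with a $G$-structure, meaning an orientation or a spin structure. Then $V$ determines a bundle $E^M$ and a Dirac-type operator $D^M$, and
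\[
(D^M)^2=\nabla^*\nabla+{\mathcal R}^M,
\]
where the Weitzenb\"ock term ${\mathcal R}^M$ is linear in the curvature. For the spinor module, ${\mathcal R}^M=\scal/4$.

The general convergence theorem of \cite[Theorem 3]{Lott} assumes bounded diameter and bounded sectional curvature. It says that along a subsequence, the eigenvalues of $|D^{M_i}|$ converge to those of the square root of a Laplace-type operator on a limit of frame bundles. When the limit space is smooth, there is a first-order limit operator \cite[Theorem 2]{Lott}, which Roos \cite{Roos} computed explicitly under the same curvature assumption. Circle bundles had been treated by Ammann and B\"ar \cite{AB}.

We assume instead that for some $d_0,K>0$,
\begin{equation} \label{ric}
\diam(M_i)\le d_0,\qquad \Ric(M_i)\ge -K,
\end{equation}
and
\begin{equation} \label{weitz}
{\mathcal R}^{M_i}\ge -K.
\end{equation}
For the spinor module, (\ref{weitz}) follows from (\ref{ric}) after enlarging $K$. For any $V$, both follow from the assumptions of \cite{Lott}.

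Let $m_i$ be the Riemannian measure of $M_i$, normalized to have mass one. A subsequence of $(M_i,m_i)$ converges in the measured Gromov--Hausdorff topology to a space $(X,m)$, and we realize the convergence inside a compact metric space $Z$. The space $X$ has a measurable Euclidean cotangent bundle $T^*X$ \cite{CC3}. We say that the spectra of operators $D_i$ \emph{converge} to the spectrum of $D$ if each bounded interval whose endpoints are not eigenvalues of $D$ contains, for large $i$, equally many eigenvalues of $D_i$ and of $D$, counted with multiplicity.

\begin{theorem} \label{thm1}
Let $\{M_i\}_{i=1}^\infty$ be connected closed Riemannian $n$-manifolds with $G$-structures, satisfying (\ref{ric}) and (\ref{weitz}). After passing to a subsequence, with limit $(X,m)$, there are\\
1. A measurable Hermitian vector bundle $E^X$ on $X$, of almost everywhere constant rank $\rho\in\{0,\ldots,\dim V\}$, with a Clifford multiplication $c:T^*X\to\End(E^X)$,\\
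2. A self-adjoint operator $D^X$ on $L^2(X;E^X)$ with compact resolvent, whose domain is preserved by each Lipschitz function $f$, with
\begin{equation} \label{leib}
D^X(f\psi)=f\,D^X\psi+c(df)\,\psi,
\end{equation}
3. Isometric embeddings $\iota_i:L^2(X;E^X)\to L^2(M_i;E^{M_i})$ with $\|f\iota_i\psi-\iota_i(f\psi)\|\to0$ for all $f\in C(Z)$ and all $\psi$,\\
such that for every $F\in C_0(\R)$,
\begin{equation} \label{conv}
\lim_{i\to\infty}\big\|F(D^{M_i})-\iota_i\,F(D^X)\,\iota_i^*\big\|=0 .
\end{equation}
In particular, the spectra of the $D^{M_i}$ converge to that of $D^X$.
\end{theorem}

Thus for spinors the two-sided sectional curvature bound is replaced by the hypothesis of Cheeger and Colding. Moreover, the limit operator is of first order even when $X$ is singular, and it records the signs of the eigenvalues. The case $\rho=0$ is the case in which all eigenvalues escape to infinity. For general $V$ one cannot omit (\ref{weitz}), even if the sectional curvature is nonnegative; see the end of Section \ref{sect3}.

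For second-order operators on bundles, there are earlier results without sectional curvature bounds. Kasue \cite{Kasue} studied the convergence of connection Laplacians under uniform heat kernel bounds. Hattori \cite{Hattori} did so under a lower Ricci bound, with bounds on the curvature of the bundle and on its divergence. Honda \cite{Honda} treated $1$-forms and tensors in the noncollapsed case with two-sided Ricci bounds. Our compactness argument, which rests on semigroup domination \cite{HSU}, belongs to this circle of ideas.

The main issue in Theorem \ref{thm1} is the constancy of the rank. With bounded curvature, the fiber of $E^X$ is the space of affine-parallel sections over an infranilmanifold, and constancy comes from the fibration theorem. Under (\ref{ric}) there is no fibration. Instead we transport sections of $E^X$ along gradient vector fields, and we show that no mass is lost by a commutator argument in the style of DiPerna--Lions \cite{DL} and Ambrosio--Trevisan \cite{AT}. Flows were used by Colding--Naber \cite{CN} and Bru\`e--Semola \cite{BS} to prove that the dimension of $X$ is constant.

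The constancy of the rank gives a localized form of the Lichnerowicz theorem.

\begin{theorem} \label{thm2}
Given $n$ and $K,d_0,\epsilon,\Lambda>0$, there is an $A<\infty$ with the following property. Let $M$ be a connected closed spin $n$-manifold with $\diam(M)\le d_0$ and $\Ric\ge-K$. If $\scal\ge A$ on a set of volume at least $\epsilon\vol(M)$, then the spin Dirac operator has no eigenvalue in $[-\Lambda,\Lambda]$. In particular, $\widehat A(M)=0$.
\end{theorem}

In a collapse, $(X,m)$ does not determine $D^X$, as is already seen in \cite{Lott,Roos}. Without collapse it does, up to discrete choices. In Section \ref{sect4} we use harmonic charts to define $G$-structures on a noncollapsed limit space and their Dirac-type operators. The definitions make no reference to an approximating sequence, and they reduce to the usual ones on a smooth manifold. For a given oriented atlas there is at most one $\SO(n)$-structure, and any two $\Spin(n)$-structures differ by a locally constant $\Z_2$-valued cocycle.

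\begin{theorem} \label{thm3}
In Theorem \ref{thm1}, suppose in addition that $\inf_i\vol(M_i)>0$. Then $\rho=\dim V$, and $D^X$ is the closure of the Dirac-type operator of a $G$-structure on $X$.
\end{theorem}

The last two results hold for every $V$, without (\ref{weitz}). The first concerns the question of uniform upper bounds, which is considered in \cite[Theorem 4]{Lott}.

\begin{theorem} \label{thm4}
If $\diam(M)\le d_0$, $\Ric(M)\ge-K$ and $\vol(M)\ge v_0>0$, then the $k$-th eigenvalue of $|D^M|$ is bounded above in terms of $n$, $V$, $K$, $d_0$, $v_0$ and $k$.
\end{theorem}

\begin{theorem} \label{thm5}
Let $\{M_i\}_{i=1}^\infty$ be connected closed Riemannian $n$-manifolds with $G$-structures and $\Ric\ge-K$, which converge in the Gromov--Hausdorff topology to a smooth closed Riemannian $n$-manifold $X$. Let $V$ be any $G$-Clifford module. After passing to a subsequence, there is a $G$-structure on $X$ such that the spectra of the $D^{M_i}$ converge to that of the usual Dirac-type operator $D^X$. Furthermore, for all $p$ and $k$, the $k$-th eigenvalue of the $p$-form Laplacian of $M_i$ converges to that of $X$, along the whole sequence.
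\end{theorem}

For comparison, uniform bounds on $p$-form eigenvalues were obtained in \cite{BMT} from lower bounds on both the Ricci curvature and the injectivity radius.

Our results are qualitative. We do not obtain quantitative statements like those of \cite[Theorems 1 and 2]{Lott}, and in the collapsed case we do not give a formula for the zeroth-order part of $D^X$.

\section{Dirac-type Operators and Ricci Limit Spaces} \label{sect2}

In this section we prove all of Theorem \ref{thm1} except the constancy of the rank. We assume (\ref{ric}) and (\ref{weitz}), and write $D_i=D^{M_i}$. Pointwise inner products are denoted by $\langle\cdot,\cdot\rangle$. The $L^2$-inner product $(\cdot,\cdot)$ and norm $\|\cdot\|$ use the normalized measure. Put $\|\psi\|_D=\|\psi\|+\|D\psi\|$. The letter $C$ denotes constants that do not depend on $i$, and $\triangle$ is the nonnegative scalar Laplacian.

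Let a skew matrix $(A_{ab})$ act on $V$ by $\frac12\sum A_{ab}\sigma^{ab}$, with $\sigma^{ab}=-\sigma^{ba}$. Let $c^j$ be Clifford multiplication by the $j$-th basis vector. In a local oriented orthonormal frame, lifted to the principal $G$-bundle,
\begin{equation} \label{local}
D=\sum_j c^j\Big(e_j+\frac12\sum_{a,b}\omega_{abj}\,\sigma^{ab}\Big),\qquad
\omega_{abj}=\langle\nabla_{e_j}e_b,e_a\rangle .
\end{equation}
We have
\begin{equation} \label{gard}
|D\psi|^2\le n|\nabla\psi|^2,\qquad \|\nabla\psi\|^2\le\|D\psi\|^2+K\|\psi\|^2 .
\end{equation}
Let $\{\phi_{i,k}\}_{k\ge1}$ be an orthonormal basis of eigensections of $D_i$, with eigenvalues $\lambda_{i,k}$ ordered by absolute value.

\begin{proposition} \label{prop1}
For $D=D_i$ and $t>0$,
\begin{equation} \label{linf}
\|e^{-tD^2}\psi\|_\infty\le e^{Kt}\|\psi\|_\infty,\qquad
\|De^{-tD^2}\psi\|_\infty\le\sqrt{\frac n{2t}}\;e^{Kt}\|\psi\|_\infty .
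\end{equation}
Also, with $C$ independent of $k$,
\begin{equation} \label{weyl}
k+\|\phi_{i,k}\|_\infty^2\le C\,(1+|\lambda_{i,k}|)^n .
\end{equation}
\end{proposition}
\begin{proof}
If $\partial_t\eta=-D^2\eta$, then $(\partial_t+\triangle)|\eta|^2\le-\frac2n|D\eta|^2+2K|\eta|^2$. Apply this to $\psi_t=e^{-tD^2}\psi$ and to $D\psi_t$. It follows that $|\psi_t|^2+\frac{2t}n|D\psi_t|^2$ is a subsolution of $\partial_t+\triangle-2K$. Hence
\[
|\psi_t|^2+\tfrac{2t}n|D\psi_t|^2\le e^{2Kt}\,e^{-t\triangle}|\psi|^2,
\]
which gives (\ref{linf}). By the Li--Yau and Bishop--Gromov inequalities, the kernel of $e^{-t\triangle}$ with respect to $m_i$ is at most $Ct^{-n/2}$ for $t\le1$. So the map $\psi\mapsto\psi_t(x)$ has squared norm at most $Ct^{-n/2}$ on $L^2$. Its rank is at most $\dim V$, and therefore
$\sum_l e^{-2t\lambda_{i,l}^2}|\phi_{i,l}(x)|^2\le Ct^{-n/2}$.
Take $t=(1+\lambda_{i,k}^2)^{-1}$. The term $l=k$ gives the bound on $\phi_{i,k}$, and integration in $x$ gives the bound on $k$.
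\end{proof}

We recall some facts about functions from \cite{CC3,GMS,AH1,AH2}. An $L^2$-bounded sequence of functions $f_i$ on $M_i$ converges weakly, $f_i\weak f$, if $f_im_i\to fm$ weakly as measures on $Z$. It converges strongly, $f_i\to f$, if in addition $\|f_i\|\to\|f\|$. Bounded sequences have weakly convergent subsequences, and the pairing of a weakly and a strongly convergent sequence converges. Strong convergence is preserved by sums, and by continuous functions of finitely many uniformly bounded sequences. Multiplication by a uniformly bounded strongly convergent sequence preserves both kinds of convergence. Here and below, ``uniformly bounded'' means bounded in $L^\infty$. Furthermore:

\smallskip\noindent
(S1) A sequence that is bounded in $H^1$ has a strongly convergent subsequence, with limit in $H^1(X)$.

\noindent
(S2) Suppose that $f_i\to f$, with $df_i$ and $\triangle f_i$ uniformly bounded, and that $f_i'\to f'$ is bounded in $H^1$. Then $\langle df_i,df_i'\rangle\weak\langle df,df'\rangle$. The convergence is strong if $df_i'$ and $\triangle f_i'$ are also uniformly bounded.

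\noindent
(S3) Along a subsequence, there is an orthonormal basis of real eigenfunctions of $\triangle$ on $X$, each of which is the limit of eigenfunctions $f_i$ on $M_i$ with convergent eigenvalues. The $f_i$ and $df_i$ are uniformly bounded. By Bochner's formula, $\|\nabla df_i\|$ is bounded.

\smallskip\noindent
Statements (S1) and (S2) also hold locally on balls, and for pointed limits.

We now construct the limit. Pass to a subsequence so that for each $k$, $\lambda_{i,k}\to\lambda_k\in[-\infty,\infty]$. Let $I$ be the set of $k$ for which $\lambda_k$ is finite. It is an initial segment of $\Z^+$, possibly empty. For $k,l\in I$, the functions $\langle\phi_{i,k},\phi_{i,l}\rangle$ are bounded in $L^\infty$ and in $H^1$, by (\ref{gard}) and (\ref{weyl}). So we may assume that they converge strongly to functions $a_{kl}$.

For almost every $x$, the matrix $(a_{kl}(x))$ is positive semidefinite. Its rank $\rho(x)$ is at most $\dim V$, since its minors are limits of the corresponding minors on $M_i$. Let $E^X_x$ be the quotient of $\bigoplus_{k\in I}\C$ by the null space of this Hermitian form, and let $\phi_k(x)$ be the class of the $k$-th basis vector. The Gram--Schmidt process makes $E^X$ a measurable field of Hermitian spaces, of dimensions $\rho(x)$. The sections $\phi_k$ are bounded and orthonormal. Let ${\mathcal F}$ be their algebraic span.

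We claim that ${\mathcal F}$ is dense in $L^2(X;E^X)$. For a section $\psi_i$ on $M_i$,
\begin{equation} \label{tail}
0\le\|\psi_i\|^2-\sum_{l\le N}|(\psi_i,\phi_{i,l})|^2\le\lambda_{i,N+1}^{-2}\,\|D_i\psi_i\|^2 .
\end{equation}
Apply this to $\psi_i=f\phi_{i,k}$, with $f$ Lipschitz on $Z$ and $k,N\in I$, and let $i\to\infty$. Then take $N=\max I$ if $I$ is finite, and otherwise let $N\to\infty$ and use (\ref{weyl}). We obtain $\|f\phi_k\|^2=\sum_{l\in I}|(f\phi_k,\phi_l)|^2$. Thus $f\phi_k\in\overline{\mathcal F}$. A section that is orthogonal to all $f\phi_k$ vanishes, so the claim follows.

Define the self-adjoint operator $D^X$ by $D^X\phi_k=\lambda_k\phi_k$, and put $\iota_i\phi_k=\phi_{i,k}$. By (\ref{weyl}), $D^X$ has compact resolvent. The operator in (\ref{conv}) is diagonal, with entries $F(\lambda_{i,k})-F(\lambda_k)$, where $F(\pm\infty)=0$. So (\ref{conv}) also follows from (\ref{weyl}).

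For sections, write $\psi_i\to\psi$ if $\|\psi_i-\iota_i\psi\|\to0$. Write $\psi_i\weak\psi$ if $\|\psi_i\|$ is bounded and $\iota_i^*\psi_i$ converges weakly to $\psi$. As usual, weak convergence together with convergence of the norms is equivalent to strong convergence.

\begin{lemma} \label{lem1}
1. If $\|\psi_i\|_D$ is bounded and $\psi_i\weak\psi$, then $\psi_i\to\psi$, $\psi\in\Dom(D^X)$ and $D_i\psi_i\weak D^X\psi$.\\
2. If $\psi_i\to\psi$, then $|\psi_i|\to|\psi|$. If also $\eta_i\to\eta$ and $f_i\to f$ are uniformly bounded, then $\langle\psi_i,\eta_i\rangle\to\langle\psi,\eta\rangle$ and $f_i\psi_i\to f\psi$.\\
3. If $\psi_i\weak\psi$, then $\|\psi\|_\infty\le\liminf\|\psi_i\|_\infty$.\\
4. Let $S$ be a section of $\Hom(\C^N,E^X)$ with pointwise operator norm at most one. There are sections $S_i$ of $\Hom(\C^N,E^{M_i})$ with the same bound such that $S_iz\to Sz$ for all $z\in\C^N$.\\
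5. If $\psi\in\Dom(D^X)$ is bounded, there are smooth $\psi_i\to\psi$ with $D_i\psi_i\to D^X\psi$ and $\limsup\|\psi_i\|_\infty\le\|\psi\|_\infty$.
\end{lemma}
\begin{proof}
Part 1 follows from (\ref{tail}) and $(D_i\psi_i,\phi_{i,k})=\lambda_{i,k}(\psi_i,\phi_{i,k})$.

The first two claims of part 2 hold by construction if $\psi_i=\iota_i\psi$ and $\eta_i=\iota_i\eta$ with $\psi,\eta\in{\mathcal F}$. Such sequences are uniformly bounded. The general case follows by $L^2$-approximation, first of $\eta$ with $\psi\in{\mathcal F}$ fixed, and then of $\psi$. It follows that $(f_i\psi_i,\phi_{i,k})\to(f\psi,\phi_k)$ and $\|f_i\psi_i\|\to\|f\psi\|$, which is the third claim.

For part 3, we have $|(\psi,\eta)|\le\liminf\|\psi_i\|_\infty\|\iota_i\eta\|_{L^1}$ for all $\eta\in L^2$, and $\|\iota_i\eta\|_{L^1}\to\|\eta\|_{L^1}$ by part 2.

For part 4, apply $\iota_i$ to the columns of $S$ and replace each resulting column $s$ by $s/\max(1,|s|)$. The change has length $(|s|-1)_+$, which tends to zero in $L^2$. By part 2 the Gram matrices now converge strongly, and hence so do the pointwise operator norms $\nu_i$. Divide by $\max(1,\nu_i)$, which converges to one.

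For part 5, use part 4 to choose $\psi_i'\to\psi$ with $\|\psi_i'\|_\infty\le\|\psi\|_\infty$. By (\ref{conv}) and (\ref{linf}), $\psi_i=e^{-t_iD_i^2}\psi_i'$ works if $t_i\to0$ slowly enough.
\end{proof}

Part 2 gives the property of $\iota_i$ stated in Theorem \ref{thm1}. Parts 3 and 4, with (\ref{conv}), show that (\ref{linf}) holds for $D^X$. Parts 2 and 5, with (\ref{gard}) and (S1), show that
\begin{equation} \label{pair}
\langle\psi,\eta\rangle\in H^1(X)\quad\text{for bounded }\psi,\eta\in\Dom(D^X).
\end{equation}

\begin{proposition} \label{prop2}
There is a measurable fiberwise linear map $c:T^*X\to\End(E^X)$ satisfying (\ref{cliff}), such that $f\psi\in\Dom(D^X)$ and (\ref{leib}) holds whenever $f$ is Lipschitz and $\psi\in\Dom(D^X)$. The same holds when $f\in H^1(X)$ and $\psi\in\Dom(D^X)$ are both bounded.
\end{proposition}
\begin{proof}
Let ${\mathcal A}$ be the real span of the basis in (S3). Given $f\in{\mathcal A}$, let $f_i$ be the corresponding combination of eigenfunctions on $M_i$. Given $\psi\in{\mathcal F}$, put $\psi_i=\iota_i\psi$. Lemma \ref{lem1} shows that $f\psi\in\Dom(D^X)$ and
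\[
c(df_i)\psi_i=D_i(f_i\psi_i)-f_iD_i\psi_i\ \weak\ D^X(f\psi)-fD^X\psi=:C_f\psi .
\]
The sections $c(df_i)\psi_i$ are uniformly bounded, and
\[
|\nabla(c(df_i)\psi_i)|\le|\nabla df_i||\psi_i|+|df_i||\nabla\psi_i|
\]
is bounded in $L^2$. So the convergence is strong, by Lemma \ref{lem1}.1. Lemma \ref{lem1}.2 and (S2) now give
\[
|C_f\psi|=|df|\,|\psi|,\qquad\langle C_f\psi,\eta\rangle=-\langle\psi,C_f\eta\rangle .
\]
As ${\mathcal A}$ and ${\mathcal F}$ have countable bases, these identities hold outside a single null set for all $f\in{\mathcal A}$ and $\psi,\eta\in{\mathcal F}$. By bilinearity, $(C_f\psi)(x)$ then depends only on $df(x)$ and $\psi(x)$. Since ${\mathcal A}$ is dense in $H^1(X)$, the covectors $df(x)$ fill $T_x^*X$ for almost every $x$. This defines $c$ and proves (\ref{cliff}).

We extend (\ref{leib}) using the closedness of $D^X$. For $\psi\in{\mathcal F}$ it extends to all $f\in H^1(X)$. For Lipschitz $f$ it then extends to $\Dom(D^X)$, as ${\mathcal F}$ is a core. For the last statement, approximate $f$ in $H^1$ and almost everywhere by uniformly bounded Lipschitz functions.
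\end{proof}

\section{The Rank of the Limit Bundle} \label{sect3}

The commutator of $D$ with a covariant derivative contains the curvature of $E^M$, which we do not control. The next lemma eliminates it. The lemma is related to the formula of Bourguignon and Gauduchon \cite{BG} for the variation of $D$ with the metric; see also \cite[Proposition 1]{Lott}.

\begin{lemma} \label{lem2}
Let $Y$ be a smooth vector field on a closed manifold $M$. For smooth sections $\psi$ and $\eta$ of $E^M$,
\[
\big|(\nabla_Y\psi,D\eta)+(D\psi,\nabla_Y\eta)\big|
\le C(n,V)\int_M|\nabla Y|\,\big(|\nabla\psi||\eta|+|\psi||\nabla\eta|\big).
\]
\end{lemma}
\begin{proof}
The sum on the left equals $([D,\nabla_Y]\psi,\eta)-((\dv Y)D\psi,\eta)$, and
\[
[D,\nabla_Y]\psi=\sum_jc^j\,\nabla_{\nabla_{e_j}Y}\psi
+\frac12\sum_{a,b,j}\langle R(e_j,Y)e_b,e_a\rangle\,c^j\sigma^{ab}\psi .
\]
Only the curvature term needs attention. By the symmetries of the Riemann tensor,
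\[
\langle R(e_j,Y)e_b,e_a\rangle=\langle R(e_a,e_b)Y,e_j\rangle
=\langle\nabla^2_{a,b}Y-\nabla^2_{b,a}Y,e_j\rangle .
\]
So that term contributes $\int\sum\langle\nabla^2_{a,b}Y,e_j\rangle\,\langle c^j\sigma^{ab}\psi,\eta\rangle$. The tensor $c^j\sigma^{ab}$ is parallel, and an integration by parts in the index $a$ proves the lemma.
\end{proof}

Fix a nonconstant eigenfunction $f$ from (S3), or its negative, and let $f_i$ be the approximating eigenfunctions. Put
\[
Y_i=\nabla f_i,\qquad L_i=\nabla_{Y_i},\qquad q_i=\dv Y_i=-\triangle f_i .
\]
The $q_i$ are uniformly bounded and converge to $q=-\triangle f$. By (\ref{gard}), $\|L_i\psi\|\le C\|\psi\|_D$. Pass to a subsequence along which $L_i\phi_{i,k}$ converges weakly for each $k\in I$, and call the limit $L\phi_k$. Then $L$ extends to $\Dom(D^X)$, with $\|L\psi\|\le C\|\psi\|_D$. Approximation by ${\mathcal F}$ in the graph norm shows that $L_i\psi_i\weak L\psi$ whenever $\psi_i\to\psi$ and $D_i\psi_i\to D^X\psi$. In particular,
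\begin{equation} \label{skew}
2\Real(L\psi,\psi)=-(q\psi,\psi),\qquad\psi\in\Dom(D^X).
\end{equation}
Put ${\mathcal B}(\psi,\eta)=(L\psi,D^X\eta)+(D^X\psi,L\eta)$. Apply Lemma \ref{lem2} to the approximations of Lemma \ref{lem1}.5, and recall that $\|\nabla Y_i\|$ is bounded. For bounded $\psi,\eta\in\Dom(D^X)$ we obtain
\begin{equation} \label{comm}
|{\mathcal B}(\psi,\eta)|\le C\big(\|\psi\|_D\|\eta\|_\infty+\|\psi\|_\infty\|\eta\|_D\big).
\end{equation}

We consider weakly continuous families $\{\psi(t)\}_{t\in[0,1]}$ in $L^2(X;E^X)$ that solve $\partial_t\psi=-L\psi$ in the sense that
\begin{equation} \label{transp}
(\psi(t),\eta)-(\psi(0),\eta)=\int_0^t\big(\psi(s),(L+q)\eta\big)\,ds,\qquad\eta\in\Dom(D^X).
\end{equation}

\begin{proposition} \label{prop3}
Let $S$ be a section of $\Hom(\C^N,E^X)$ with pointwise operator norm at most one. There are sections $\{S(t)\}_{t\in[0,1]}$ with the same bound such that $S(0)=S$ and $S(t)z$ solves (\ref{transp}) for each $z\in\C^N$.
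\end{proposition}
\begin{proof}
Take $S_i$ from Lemma \ref{lem1}.4 and fix $\nu\in(0,1)$. On $M_i$, solve
\[
\partial_t\psi_i=-L_i\psi_i-\nu(D_i^2+K)\psi_i,\qquad\psi_i(0)=S_iz .
\]
The solution is linear in $z$. By (\ref{weitz}), $(\partial_t+Y_i+\nu\triangle)|\psi_i|^2\le0$, so $|\psi_i|\le|z|$. Also
$\frac d{dt}\|\psi_i\|^2\le(q_i\psi_i,\psi_i)-2\nu\|D_i\psi_i\|^2$, so
\begin{equation} \label{visc}
\int_0^1\|D_i\psi_i\|^2\,dt\le C|z|^2/\nu .
\end{equation}
For $k\in I$,
\begin{equation} \label{coef}
\frac d{dt}(\psi_i,\phi_{i,k})=\big(\psi_i,(L_i+q_i)\phi_{i,k}\big)-\nu(\lambda_{i,k}^2+K)(\psi_i,\phi_{i,k}),
\end{equation}
and the right-hand side is bounded independently of $i$, $\nu$ and $t$. By the Arzel\`a--Ascoli theorem, along a subsequence $\psi_i(t)\weak\psi^\nu(t)$ for all $t$ and $z$. By Lemma \ref{lem1}.3, $|\psi^\nu(t)|\le|z|$. From (\ref{tail}) and (\ref{visc}),
\[
\int_0^1\|\psi_i(t)-\iota_i\psi^\nu(t)\|^2\,dt\to0 .
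\]
As $L_i\phi_{i,k}\weak L\phi_k$, the integrated form of (\ref{coef}) passes to the limit.

Now let $\nu\to0$ and apply the Arzel\`a--Ascoli theorem again. We obtain weak limits $\psi(t)=S(t)z$ with $|\psi(t)|\le|z|$. They satisfy (\ref{transp}) for $\eta\in{\mathcal F}$, and hence for all $\eta\in\Dom(D^X)$.
\end{proof}

\begin{proposition} \label{prop4}
If $\psi(t)$ solves (\ref{transp}) and $\sup_t\|\psi(t)\|_\infty<\infty$, then
\[
\|\psi(t)\|^2-\|\psi(0)\|^2=\int_0^t(q\psi(s),\psi(s))\,ds .
\]
\end{proposition}
\begin{proof}
Write $D=D^X$, and put $Q=(1+\epsilon^2D^2)^{-1}$ with $K\epsilon^2\le\frac12$. By (\ref{transp}), the path $Q^{1/2}\psi(t)$ is Lipschitz in $L^2$, and for almost every $t$,
\[
\frac d{dt}(\psi,Q\psi)=2\Real\big(\psi,(L+q)Q\psi\big).
\]
Put $\xi=Q\psi$ and $\eta=\epsilon D\xi$. Both lie in $\Dom(D)$, and $\epsilon D\eta=\psi-\xi$. Therefore
$\epsilon\,{\mathcal B}(\eta,\xi)=(L\eta,\eta)+(\psi-\xi,L\xi)$.
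With (\ref{skew}) this gives
\begin{equation} \label{energy}
\frac d{dt}(\psi,Q\psi)=2\Real(q\psi,\xi)-(q\xi,\xi)+(q\eta,\eta)+2\epsilon\Real{\mathcal B}(\eta,\xi).
\end{equation}
Since $Q=\int_0^\infty e^{-s}e^{-s\epsilon^2D^2}ds$, the estimates (\ref{linf}) for $D^X$ imply that
$\|\xi\|_\infty+\|\eta\|_\infty\le C\|\psi\|_\infty$, with $C$ independent of $\epsilon$. Then (\ref{comm}) gives
\[
\epsilon\,|{\mathcal B}(\eta,\xi)|\le C\|\psi\|_\infty\big(\epsilon\|\psi\|+\|\psi-\xi\|+\|\eta\|\big).
\]
For each fixed $t$, the spectral theorem shows that $\xi\to\psi$ and $\eta\to0$ in $L^2$ as $\epsilon\to0$. Integrate (\ref{energy}) and apply dominated convergence.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{thm1} :}\\
It remains to show that the function $\rho$ is constant. Take $N=\dim V$. Let $S(x)$ send the first $\rho(x)$ basis vectors of $\C^N$ to a measurably chosen orthonormal basis of $E_x^X$, and the other basis vectors to zero. Let $S(t)$ be given by Proposition \ref{prop3}. At a point $x$, it is a contraction with values in a space of dimension $\rho(x)$. So the pointwise Hilbert--Schmidt norms satisfy
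\[
|S(t)|^2\le\rho=|S(0)|^2 .
\]
Proposition \ref{prop4}, applied to the columns, gives
\[
0\ \ge\ \int_X\big(|S(t)|^2-\rho\big)\,dm=\int_0^t\!\int_Xq\,|S(s)|^2\,dm\,ds .
\]
The right-hand side is $O(t)$, so $|S(t)|^2\to\rho$ in $L^1$ as $t\to0$. Dividing by $t$ and letting $t\to0$, we get $\int_Xq\rho\,dm\le0$. Replacing $f$ by $-f$ gives the opposite inequality. Thus $\rho$ is orthogonal to every nonconstant member of the eigenbasis of $\triangle$, and so it is constant. \hfill$\square$

\medskip\noindent
{\bf Proof of Theorem \ref{thm2} :}\\
If the theorem fails, there are manifolds $M_i$ whose Dirac operators have an eigenvalue in $[-\Lambda,\Lambda]$, and sets $A_i\subset M_i$ with $m_i(A_i)\ge\epsilon$ on which $\scal\ge i$. Apply Theorem \ref{thm1}. As $I\ne\emptyset$, we have $\rho\ge1$. We may assume that $1_{A_i}\weak a$, where $a\ge0$ and $\int a\,dm\ge\epsilon$. For $k\in I$, the Lichnerowicz formula gives
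\[
i\int_{A_i}|\phi_{i,k}|^2\,dm_i\le4\lambda_{i,k}^2+nK .
\]
Hence $\int a\,|\phi_k|^2\,dm=0$ for all $k\in I$. The $\phi_k$ span the fibers of $E^X$, so $\rho=0$ on the set $\{a>0\}$, which has positive measure. This contradicts the constancy of $\rho$. \hfill$\square$

\medskip\noindent
{\bf Example :}\\
Theorem \ref{thm1} is false without (\ref{weitz}). Let $M_\ell$ be a $2$-sphere of nonnegative curvature, made of a flat cylinder of circumference $2\pi$ and length $\ell$ and two fixed caps. Choose $V$ so that $E^{M_\ell}$ is the spinor bundle twisted by the complex line bundle $TM_\ell$. By the index theorem, $D^{M_\ell}$ has a nonzero kernel. The holonomy of $E^{M_\ell}$ around the cylinder is $-1$, so $\int|\nabla\psi|^2\ge\frac14\int|\psi|^2$ on the cylinder. By Neumann bracketing, the number of eigenvalues of $\nabla^*\nabla+{\mathcal R}$ below $\frac14$ is bounded independently of $\ell$.

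Now rescale distances by $1/\ell$. The manifolds converge to an interval with Lebesgue measure, and any limit of the spectra is finite and nonempty. But the space of $L^2$-sections of a measurable bundle on an interval is zero or infinite-dimensional.

\section{Convergence to a Noncollapsed Space} \label{sect4}

In this section we assume (\ref{ric}) and $\inf_i\vol(M_i)>0$. We use (\ref{weitz}) only in the proof of Theorem \ref{thm3}. By \cite{CC1,CC3}, the Riemannian measures converge to the $n$-dimensional Hausdorff measure of $X$, we have $m(B_s(x))\le Cs^n$, and $T^*X$ has rank $n$. A point is \emph{regular} if its tangent cones are $\R^n$. The remaining points form a set of Hausdorff dimension at most $n-2$.

Let $\delta=\delta(n)>0$ be a small number, to be fixed shortly.

\begin{definition} \label{def1}
On a manifold with $\Ric\ge-K$, or on a noncollapsed limit of such manifolds, let $Kr^2<\delta$. A chart of radius $r$ at $x$ is an $\R^n$-valued harmonic map $u$, defined near the closed ball of radius $100r$ about $x$, with $u(x)=0$, which is a Gromov--Hausdorff approximation from this ball to $\overline{B_{100r}(0)}$ with error less than $\delta r$.
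\end{definition}

We use two known results. The first is harmonic approximation \cite{AH2}: a harmonic function on a ball in a limit space is, on any smaller ball and along a subsequence, a uniform limit of harmonic functions on the approximating spaces. Hence there is a chart at every regular point of $X$, and each chart on $X$ is, along a subsequence, a limit of charts on $M_i$.

The second is the canonical Reifenberg theorem of Cheeger, Jiang and Naber \cite[Theorem 7.10]{CJN}. Its proof applies to every almost splitting map, and it is stated in that form in \cite[Theorem 5.19]{CMT}. For small $\delta$, a chart is an almost splitting map on $B_{50r}(x)$. So given $\epsilon_0>0$, we can choose $\delta$ such that every chart on a smooth manifold restricts to a diffeomorphism from $B_{10r}(x)$ onto an open set, and on this ball
\begin{equation} \label{holder}
|u(y)-u(y')|\ge C^{-1}\,r^{-\epsilon_0}\,d(y,y')^{1+\epsilon_0}.
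\end{equation}
We fix such a $\delta<1/100$ for $\epsilon_0=1/(200n)$.

Given a chart, put
\[
h=(h^{ab})=(\langle du^a,du^b\rangle),\qquad J=\det h,\qquad w=J^3 .
\]
We write $\avg_B$ for the mean value over $B$.

\begin{lemma} \label{lem3}
For a chart on a smooth manifold,
\[
\sup_{B_{2r}(x)}|du|+r^2\avg_{B_{2r}(x)}|dh|^2+\avg_{B_{2r}(x)}J^{-100}\le C(n).
\]
\end{lemma}
\begin{proof}
Take $r=1$. The first two bounds hold on $B_4(x)$, by the gradient estimate and Bochner's formula. Let $\mu$ be the smallest eigenvalue of $h$, and let $y\in B_2(x)$ and $0<s\le1$. Since $u$ is open, (\ref{holder}) implies that $u(B_s(y))$ contains the ball of radius $C^{-1}s^{1+\epsilon_0}$ about $u(y)$. So for each unit vector $a\in\R^n$, we have $\sup_{B_s(y)}|d(a\cdot u)|\ge C^{-1}s^{\epsilon_0}$. The function $|d(a\cdot u)|^2$ is a subsolution of $\triangle-2K$. By the mean value inequality, there is a $\kappa=\kappa(n)>0$ such that
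\[
\avg_{B_{2s}(y)}h\ \ge\ 2\kappa s^{2\epsilon_0}
\]
as quadratic forms. The Poincar\'e and Chebyshev inequalities now give
\[
\vol\big(\{\mu<\kappa s^{2\epsilon_0}\}\cap B_{2s}(y)\big)\le Cs^{2-4\epsilon_0}\int_{B_{2s}(y)}|dh|^2\,d\!\vol .
\]
Sum this over a cover of $B_2(x)$ with bounded overlap. It follows that for all $t>0$, the set $\{\mu<t\}$ has relative volume at most $Ct^{200n-2}$ in $B_2(x)$. As $J\ge\mu^n$, the lemma follows.
\end{proof}

A chart determines the orthonormal frame $e_j=\sum_a(h^{-1/2})_{ja}\nabla u^a$. We have
\[
2\,\nabla du^a(\nabla u^b,\nabla u^c)=\langle du^b,dh^{ac}\rangle+\langle du^c,dh^{ab}\rangle-\langle du^a,dh^{bc}\rangle .
\]
So the connection coefficients of this frame have the form
\begin{equation} \label{omega}
\omega_{abj}=\sum_{k,l,p}W_{abj}^{klp}(h)\,\langle du^k,dh^{lp}\rangle ,
\end{equation}
where the $W$'s are universal smooth functions of a positive definite matrix. The matrix $h^{-1/2}$ is $O(\mu^{-1/2})$, and its derivative with respect to $h$ is $O(\mu^{-3/2})$. Hence $W(h)=O(J^{-2})$ for bounded $h$. In particular, $wW(h)$ extends continuously to semidefinite matrices.

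Let $u$ be a chart on $X$, and write it as a limit of charts $u_i$. By (S1) and (S2), $h_i\to h$ locally and $h\in H^1_{loc}$. The bounds of Lemma \ref{lem3} pass to the limit. In particular, $J>0$ almost everywhere on $B_{2r}(x)$. Thus (\ref{local}) and (\ref{omega}) define a differential expression ${\mathcal D}$ on $V$-valued functions on $U=B_r(x)$. We apply it to bounded functions $\varphi$ with $w\varphi\in H^1_{loc}(U)$, by setting $d\varphi=w^{-1}\big(d(w\varphi)-\varphi\,dw\big)$. It obeys the Leibniz rule for multiplication by bounded functions in $H^1_{loc}$.

An \emph{atlas} on $X$ is a countable family of charts $u_\alpha$ whose balls $U_\alpha$ cover the regular points. We regard $G$ as a group of unitary matrices.

\begin{definition} \label{def2}
A $G$-structure on $X$ consists of an atlas and a measurable cocycle $g_{\alpha\beta}:U_\alpha\cap U_\beta\to G$ that covers the matrices $(\langle e_j^\alpha,e_k^\beta\rangle)$ and satisfies $w_\alpha w_\beta\,g_{\alpha\beta}\in H^1_{loc}$.

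A section of the associated bundle is a family of measurable maps $\psi_\alpha:U_\alpha\to V$ with $\psi_\alpha=g_{\alpha\beta}\psi_\beta$. Let ${\mathcal C}$ be the space of bounded sections for which $w_\alpha\psi_\alpha\in H^1_{loc}(U_\alpha)$ and $\{{\mathcal D}_\alpha\psi_\alpha\}$ is an $L^2$-section. The Dirac-type operator of the $G$-structure is the operator ${\mathcal D}\psi=\{{\mathcal D}_\alpha\psi_\alpha\}$ with domain ${\mathcal C}$.
\end{definition}

\begin{lemma} \label{lem4}
Two $\Spin(n)$-structures with the same atlas differ by a locally constant $\Z_2$-valued cocycle. If $X$ is smooth, then a $G$-structure is a $G$-structure in the usual sense.
\end{lemma}
\begin{proof}
On an open subset of $U_\alpha\cap U_\beta$, let $g$ and $g'$ be two lifts with the stated regularity. Put $\varsigma=g^{-1}g'=\pm1$ and $\varpi=(w_\alpha w_\beta)^2$. Then $\varpi\varsigma\in H^1_{loc}$, and $|d(\varpi\varsigma)|=|d\varpi|$. The functions $\varpi\varsigma/(\varpi+\epsilon)$ tend to $\varsigma$ as $\epsilon\to0$. Their differentials have length $\epsilon|d\varpi|/(\varpi+\epsilon)^2$. This tends to zero almost everywhere and is dominated by $|d\varpi|/\varpi$, which is integrable by Lemma \ref{lem3}. By the $(1,1)$-Poincar\'e inequality, $\varsigma$ is locally constant. If $X$ is smooth, the charts are smooth coordinate systems, and we can compare $g_{\alpha\beta}$ with a local smooth lift.
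\end{proof}

Fix any atlas on $X$. We show how the $G$-structures of the $M_i$ produce one on $X$. By a diagonal argument, each $u_\alpha$ is a limit of charts $u_{\alpha,i}$. After passing to a subsequence and reversing the first coordinate of some charts, we may assume that the $u_{\alpha,i}$ preserve orientation. For a chart $u_i$ of radius $r$, the ball $B_{2r}(x_i)$ lies in the simply connected set $u_i^{-1}(B_{3r}(0))$. So on this ball the frame lifts to the principal $G$-bundle. The lift gives a unitary trivialization $\tau_i:V\to E^{M_i}$, with $D_i\tau_i=\tau_i{\mathcal D}_i$. If $v\in V$ and $\zeta$ is a Lipschitz function on $Z$ with compact support in $B_{2r}(x)$, then Lemma \ref{lem3} and (\ref{omega}) give
\begin{equation} \label{test}
\|\zeta w_i\tau_iv\|_\infty+\|\zeta w_i\tau_iv\|_D\le C .
\end{equation}

The transition functions of the lifted frames satisfy $|dg_{\alpha\beta,i}|\le C(|\omega_{\alpha,i}|+|\omega_{\beta,i}|)$. Hence $w_{\alpha,i}w_{\beta,i}\,g_{\alpha\beta,i}$ is locally bounded in $H^1$, and we may assume that it converges strongly, locally on $U_\alpha\cap U_\beta$. By Lemma \ref{lem3}, the measure of $\{w_{\alpha,i}<\epsilon\}$ tends to zero with $\epsilon$, uniformly in $i$. So the $g_{\alpha\beta,i}$ themselves converge strongly. Their limits $g_{\alpha\beta}$ form a $G$-structure on $X$.

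\medskip\noindent
{\bf Proof of Theorem \ref{thm3} :}\\
Fix a chart, and take a function $\zeta_0$ as in (\ref{test}) that equals one on $B_{3r/2}(x)$. By Lemma \ref{lem1}, we may assume that $\zeta_0w_i\tau_iv$ converges strongly to a bounded section $s^v\in\Dom(D^X)$, which is linear in $v$ and satisfies $|s^v|=|\zeta_0|\,w\,|v|$. So $\tau v=s^v/w$ defines an isometric embedding of $V$ into almost every fiber of $E^X$ over $B_{3r/2}(x)$. It follows that $\rho=\dim V$ and that $\tau$ is unitary.

Let $\zeta$ be Lipschitz on $Z$ with compact support in $B_{3r/2}(x)$. Multiply the convergent sequence by $\zeta/\max(w_i,\epsilon)$ and let $\epsilon\to0$. This shows that
\begin{equation} \label{tau}
\zeta\tau_iv\to\zeta\tau v .
\end{equation}
In particular, the relations $\tau_{\beta,i}=\tau_{\alpha,i}\,g_{\alpha\beta,i}$ pass to the limit. So the $\tau_\alpha$ identify $E^X$ with the bundle associated to the limit $G$-structure.

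By (\ref{omega}), ${\mathcal D}_i(\zeta w_iv)$ is a sum of terms $F(h_i)\langle du_i^k,d\zeta\rangle$ and $\zeta F(h_i)\langle du_i^k,dh_i^{lp}\rangle$, where the $F$'s are continuous on semidefinite matrices. By (S2), it converges weakly to ${\mathcal D}(\zeta wv)$. By (\ref{tau}) and Lemma \ref{lem1}.2, $\tau_i^{-1}\phi_{i,k}\to\tau^{-1}\phi_k$ strongly near the support of $\zeta$. Pairing the two sequences gives
\[
D^X\tau(\zeta wv)=\tau\,{\mathcal D}(\zeta wv).
\]
Replace $\zeta$ by $f\zeta$ with $f$ Lipschitz, and compare with (\ref{leib}). We see that $\tau$ intertwines the two Clifford multiplications. By Proposition \ref{prop2}, for every bounded $\varphi\in H^1(X)\otimes V$ with compact support in $U$,
\begin{equation} \label{ident}
\tau(w\varphi)\in\Dom(D^X),\qquad D^X\tau(w\varphi)=\tau\,{\mathcal D}(w\varphi).
\end{equation}

We claim that ${\mathcal C}$ is the space of bounded elements of $\Dom(D^X)$, and that $D^X={\mathcal D}$ on it. As this space contains the core ${\mathcal F}$, the claim implies the theorem.

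First, let $\psi\in\Dom(D^X)$ be bounded. The components of $w\tau^{-1}\psi$ on $U$ are the functions $\langle\psi,s^v\rangle$, which lie in $H^1$ by (\ref{pair}). Apply (\ref{ident}) to $\varphi=\zeta w\tau^{-1}\psi$, with $\zeta$ Lipschitz and compactly supported in $U$. The Leibniz rules for the two sides give $\zeta w^2D^X\psi=\zeta w^2\,\tau{\mathcal D}(\tau^{-1}\psi)$. Hence $\psi\in{\mathcal C}$ and ${\mathcal D}\psi=D^X\psi$.

Conversely, let $\psi\in{\mathcal C}$, let $\zeta$ be as before, and put $\chi_\epsilon=w^2/(w^2+\epsilon)$. Apply (\ref{ident}) to $\varphi=\zeta w\tau^{-1}\psi/(w^2+\epsilon)$. Then
\[
D^X(\zeta\chi_\epsilon\psi)=\zeta\chi_\epsilon{\mathcal D}\psi+c\big(d(\zeta\chi_\epsilon)\big)\psi .
\]
As $\epsilon\to0$, we have $\chi_\epsilon\to1$ and $d\chi_\epsilon\to0$ almost everywhere, and $|d\chi_\epsilon|\le|dw|/w\in L^1(U)$. Since $\psi$ and $\phi_k$ are bounded, we obtain
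\begin{equation} \label{green}
(\zeta\psi,D^X\phi_k)=\big(\zeta{\mathcal D}\psi+c(d\zeta)\psi,\phi_k\big).
\end{equation}
By a partition of unity, (\ref{green}) holds for every Lipschitz $\zeta$ with compact support in $\bigcup_\alpha U_\alpha$. The complement of this union is compact and has Hausdorff dimension at most $n-2$. Cover it by finitely many balls, of radii $s_l$, with $\sum s_l^{n-1}$ arbitrarily small. Cutting off around these balls gives functions $\zeta_j$ of the above type with $0\le\zeta_j\le1$, $\zeta_j\to1$ in measure and $\int|d\zeta_j|\,dm\to0$. Hence $(\psi,D^X\phi_k)=({\mathcal D}\psi,\phi_k)$ for all $k$, and so $\psi\in\Dom(D^X)$. \hfill$\square$

\medskip\noindent
{\bf Proof of Theorem \ref{thm4} :}\\
Suppose that the $k$-th eigenvalue tends to infinity along a sequence $M_i$. Pass to a limit $X$ and choose a chart on it. Take Lipschitz functions $\zeta_1,\ldots,\zeta_k$ on $Z$, with disjoint compact supports in $B_r(x)$, none of which vanishes identically on $X$. For a unit vector $v\in V$, the sections $\zeta_jw_i\tau_iv$ have disjoint supports and satisfy (\ref{test}). Their norms converge to $\|\zeta_jw\|>0$. By the minimax principle, the $k$-th eigenvalue of $D_i^2$ is bounded, which is a contradiction. \hfill$\square$

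\section{Proof of Theorem \ref{thm5}} \label{sect5}

Without (\ref{weitz}) we lose Proposition \ref{prop1} and the second inequality in (\ref{gard}). We replace them by a local compactness lemma and an $L^5$-bound.

\begin{lemma} \label{lem5}
Let $(N_i,x_i)$ be complete $n$-manifolds with $G$-structures and a uniform lower Ricci bound, converging to a smooth pointed $n$-manifold $(N,x)$. Let $u_i\to u$ be oriented charts of radius $r$ at these points. Suppose that $D\psi_i=\lambda_i\psi_i$, that $\lambda_i\to\lambda\in\R$, and that $\psi_i$ is bounded in $L^4(B_{2r}(x_i),d\!\vol)$. Put $\Omega=B_{3r/2}(0)\subset\R^n$. Then a subsequence of $\varphi_i=(\tau_i^{-1}\psi_i)\circ u_i^{-1}$ converges in $L^3(\Omega)$ to a smooth solution of ${\mathcal D}\varphi=\lambda\varphi$.
\end{lemma}
\begin{proof}
We regard everything as a function of $y=u_i\in\Omega$. We have $dy=J_i^{1/2}d\!\vol\le C\,d\!\vol$ and $|\partial_yh_i|\le CJ_i^{-1/2}|dh_i|$. So $\varphi_i$ is bounded in $L^4(\Omega)$. By Lemma \ref{lem3}, $h_i$ is uniformly bounded, $J_i^{-1}$ is bounded in $L^{100}(\Omega)$, and $\partial_yh_i$ is bounded in $L^{7/4}(\Omega)$.

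For continuous $F$ and $\zeta\in C_c(\Omega)$, (S2) and volume convergence give
\[
\int_\Omega F(h_i)\,\zeta\,dy=\int F(h_i)\,J_i^{1/2}\,\zeta(u_i)\,d\!\vol\ \longrightarrow\ \int_\Omega F(h)\,\zeta\,dy .
\]
Taking $F$ linear and quadratic shows that $h_i\to h$ in measure. Hence $\partial_yh_i\to\partial_yh$ weakly in $L^{7/4}$.

Since $e_j=\sum_b(h^{1/2})_{jb}\,\partial_b$, we can write
\[
{\mathcal D}_i\varphi=\sum_b\partial_b(A_i^b\varphi)+T_i\varphi,\qquad A_i^b=\sum_j(h_i^{1/2})_{jb}\,c^j .
\]
Here $T_i$ is linear in $\partial_yh_i$, with coefficients that are smooth functions of $h_i$ of size $O(J_i^{-2})$. These coefficients converge in $L^{11}$. As $\frac47+\frac1{11}<\frac23$, we get $T_i\to T$ weakly in $L^{3/2}$. Also, $A_i^b\to A^b$ boundedly and in measure. Now
\[
\sum_b\partial_b(A^b\varphi_i)=\sum_b\partial_b\big((A^b-A_i^b)\varphi_i\big)+(\lambda_i-T_i)\varphi_i .
\]
Put $s=12/11$. Then $(A^b-A_i^b)\varphi_i\to0$ in $L^s$, and $(\lambda_i-T_i)\varphi_i$ is bounded in $L^s$. So the right-hand side is precompact in $W^{-1,s}(\Omega)$, as is $\varphi_i$. The operator on the left is a fixed elliptic operator with smooth coefficients. By the interior elliptic estimate, $\varphi_i$ is precompact in $L^s_{loc}(\Omega)$. By the $L^4$-bound, a subsequence converges in $L^3(\Omega)$. This is enough to pass to the limit in $T_i\varphi_i$, and hence in the equation. The limit is smooth by elliptic regularity.
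\end{proof}

In the setting of the lemma, $u_i^{-1}\to u^{-1}$ uniformly on $\Omega$, and the volume densities $J_i^{-1/2}$ converge in $L^3(\Omega)$. So $\tau_i^{-1}\psi_i$ also converges strongly in the sense of Section \ref{sect2}, locally on $B_r(x)$.

The next proof follows the sharp function approach to equations with rough coefficients; see \cite{Krylov,DK}.

\begin{proposition} \label{prop5}
Under the assumptions of Theorem \ref{thm5}, for each $\Lambda$ there is a $C$ such that for large $i$, every eigensection $\psi$ of $D_i$ with eigenvalue in $[-\Lambda,\Lambda]$ satisfies $\|\psi\|_{L^5}\le C\|\psi\|$.
\end{proposition}
\begin{proof}
Let $\epsilon>0$. Choose $\theta\in(0,1)$ so that every harmonic function $\varphi:B_{3/2}(0)\to V$ with $\int|\varphi|^4\le\vol(B_2(0))$ satisfies $|\varphi-\varphi(0)|\le\epsilon/2$ on $B_\theta(0)$. We claim that there is an $r_0>0$ such that for all large $i$, all $\psi$ as in the statement, all $x\in M_i$ and all $r\le r_0$,
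\begin{equation} \label{osc}
\inf_{a\in\R}\ \avg_{B_{\theta r}(x)}\big||\psi|-a\big|\ \le\ \epsilon\,\big(\avg_{B_{2r}(x)}|\psi|^4\big)^{1/4}.
\end{equation}

If not, there are counterexamples $(\psi_i,x_i,r_i)$ along a subsequence, with $r_i\to0$. Rescale distances by $1/r_i$, and normalize $\psi_i$ so that the mean on the right is one. Since $X$ is smooth, the rescaled pointed manifolds converge to $\R^n$. This follows from volume convergence, the Bishop--Gromov inequality and volume rigidity; see \cite{CC1} or \cite[Section 2]{HP}. Choose charts of radius one that converge to the identity map, with $\R^n$ suitably oriented. The rescaled eigenvalues tend to zero. By Lemma \ref{lem5}, a subsequence of the $\psi_i$ converges to a solution $\varphi$ of $\sum c^j\partial_j\varphi=0$ on $B_{3/2}(0)$. It is harmonic, and $\int|\varphi|^4\le\vol(B_2(0))$ by Fatou's lemma. With $a=|\varphi(0)|$, the mean on the left of (\ref{osc}) has a limit that is at most $\epsilon/2$. This contradiction proves the claim.

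For a function $f$ on $M_i$, define the maximal functions
\[
{\mathcal M}f(x)=\sup_{B\ni x}\avg_B|f|,\qquad f^\#(x)=\sup_{B\ni x}\avg_B|f-\avg_Bf| ,
\]
where $B$ ranges over balls. The Fefferman--Stein inequality for a doubling probability space \cite[Section 2]{DK} says that
\[
\|f\|_{L^5}\le C_0\big(\|f^\#\|_{L^5}+\|f\|_{L^1}\big)\qquad\text{for }f\in L^5 .
\]
The constant $C_0$ and the norm of ${\mathcal M}$ on $L^{5/4}$ depend only on the doubling constant, so they are bounded independently of $i$. Take $f=|\psi|$. Balls of radius at least $\theta r_0$ have measure bounded below, so (\ref{osc}) gives
\[
f^\#\le2\epsilon\,{\mathcal M}(f^4)^{1/4}+C_\epsilon\|f\|_{L^1}.
\]
Hence $\|f\|_{L^5}\le C_1\epsilon\|f\|_{L^5}+C_\epsilon'\|f\|_{L^1}$, with $C_1$ independent of $\epsilon$ and $i$. Take $\epsilon=1/(2C_1)$.
\end{proof}

We can now prove Theorem \ref{thm5}. By volume convergence, the sequence is noncollapsed. Choose a finite atlas on $X$ and construct the limit $G$-structure as in Section \ref{sect4}. By Lemma \ref{lem4} it is a $G$-structure in the usual sense. Let $D^X$ be its Dirac-type operator.

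As in Section \ref{sect2}, pass to a subsequence so that $\lambda_{i,k}\to\lambda_k\in[-\infty,\infty]$, and let $I$ be the set of $k$ for which $\lambda_k$ is finite. By Proposition \ref{prop5} and Lemma \ref{lem5}, we may assume that for $k\in I$, the sections $\phi_{i,k}$ converge strongly in every chart. Since $g_{\alpha\beta,i}\to g_{\alpha\beta}$, the limits fit together to a smooth section $\phi_k$ with $D^X\phi_k=\lambda_k\phi_k$. A partition of unity shows that the $\phi_k$ are orthonormal. In particular, if $I$ is infinite then $|\lambda_k|\to\infty$.

Let $v\in V$, and let $\zeta$ be a Lipschitz function on $Z$ with compact support in the ball $B_r(x)$ of one of the charts. Apply (\ref{tail}) to $\zeta w_i\tau_iv$, using (\ref{test}). Let $i\to\infty$, and then let $N$ increase to the cardinality of $I$. It follows that the section of $E^X$ given by $\zeta wv$ in this chart lies in the closed span of the $\phi_k$. Such sections span a dense subspace of $L^2(X;E^X)$. Hence $I=\Z^+$ and $\{\phi_k\}$ is an eigenbasis of $D^X$. This proves the convergence of the spectra.

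Finally, take $V=\Lambda^*(\R^n)\otimes\C$, so that $D=d+d^*$. Let $\pi_p$ be the projection onto $p$-forms, and let $\Lambda>0$ lie outside the spectrum of $|D^X|$. The number of $p$-form eigenvalues of $M_i$ in $[0,\Lambda^2]$ equals $\sum_{|\lambda_{i,k}|\le\Lambda}\|\pi_p\phi_{i,k}\|^2$. This converges to the corresponding number for $X$. The limit does not depend on the subsequence, and the theorem follows. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{AH1} L. Ambrosio and S. Honda, ``New stability results for sequences of metric measure spaces with uniform Ricci bounds from below'', in \emph{Measure Theory in Non-Smooth Spaces}, De Gruyter (2017).

\bibitem{AH2} L. Ambrosio and S. Honda, ``Local spectral convergence in $RCD^*(K,N)$ spaces'', Nonlinear Anal. 177 (2018), arXiv:1703.04939.

\bibitem{AT} L. Ambrosio and D. Trevisan, ``Well-posedness of Lagrangian flows and continuity equations in metric measure spaces'', Anal. PDE 7 (2014).

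\bibitem{AB} B. Ammann and C. B\"ar, ``The Dirac operator on nilmanifolds and collapsing circle bundles'', Ann. Global Anal. Geom. 16 (1998).

\bibitem{BMT} A. Bhattacharya, S. Maity and A. Tiwari, ``Eigenvalue estimates of the Hodge Laplacian under lower Ricci curvature bound'', arXiv:2602.11913.

\bibitem{BG} J.-P. Bourguignon and P. Gauduchon, ``Spineurs, op\'erateurs de Dirac et variations de m\'etriques'', Comm. Math. Phys. 144 (1992).

\bibitem{BS} E. Bru\`e and D. Semola, ``Constancy of the dimension for $RCD(K,N)$ spaces via regularity of Lagrangian flows'', Comm. Pure Appl. Math. 73 (2020).

\bibitem{CMT} G. Carron, I. Mondello and D. Tewodrose, ``Limits of manifolds with a Kato bound on the Ricci curvature II'', arXiv:2205.01956.

\bibitem{CC1} J. Cheeger and T. Colding, ``On the structure of spaces with Ricci curvature bounded below I'', J. Differential Geom. 46 (1997).

\bibitem{CC3} J. Cheeger and T. Colding, ``On the structure of spaces with Ricci curvature bounded below III'', J. Differential Geom. 54 (2000).

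\bibitem{CJN} J. Cheeger, W. Jiang and A. Naber, ``Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below'', Ann. of Math. 193 (2021), arXiv:1805.07988.

\bibitem{CN} T. Colding and A. Naber, ``Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications'', Ann. of Math. 176 (2012).

\bibitem{DL} R. DiPerna and P.-L. Lions, ``Ordinary differential equations, transport theory and Sobolev spaces'', Invent. Math. 98 (1989).

\bibitem{DK} H. Dong and D. Kim, ``On $L_p$-estimates for elliptic and parabolic equations with $A_p$ weights'', Trans. Amer. Math. Soc. 370 (2018).

\bibitem{Fukaya} K. Fukaya, ``Collapsing of Riemannian manifolds and eigenvalues of Laplace operator'', Invent. Math. 87 (1987).

\bibitem{GMS} N. Gigli, A. Mondino and G. Savar\'e, ``Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows'', Proc. London Math. Soc. 111 (2015).

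\bibitem{Hattori} K. Hattori, ``On spectral convergence of vector bundles and convergence of principal bundles'', arXiv:1808.02292.

\bibitem{HSU} H. Hess, R. Schrader and D. Uhlenbrock, ``Kato's inequality and the spectral distribution of Laplacians on compact Riemannian manifolds'', J. Differential Geom. 15 (1980).

\bibitem{Honda} S. Honda, ``Spectral convergence under bounded Ricci curvature'', J. Funct. Anal. 273 (2017), arXiv:1510.05349.

\bibitem{HP} S. Honda and Y. Peng, ``A note on the topological stability theorem from RCD spaces to Riemannian manifolds'', arXiv:2202.06500.

\bibitem{Kasue} A. Kasue, ``Spectral convergence of Riemannian vector bundles'', Sci. Rep. Kanazawa Univ. 55 (2011).

\bibitem{Krylov} N. Krylov, ``Parabolic and elliptic equations with VMO coefficients'', Comm. Partial Differential Equations 32 (2007).

\bibitem{Lott} J. Lott, ``Collapsing and Dirac-type operators'', Geom. Dedicata 91 (2002), arXiv:math/0005009.

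\bibitem{Roos} S. Roos, ``The Dirac operator under collapse to a smooth limit space'', arXiv:1802.00630.

\end{thebibliography}
\end{document}
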